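\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal M}
\def\Ric{\operatorname{Ric}}
\def\diam{\operatorname{diam}}
\def\st{\operatorname{st}}

\begin{document}

\title[Almost constant flag curvature]{Finsler spaces of \\ almost constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov's almost flat theorem and Cheeger's finiteness theorem are proved, up to homeomorphism, for Finsler metrics of bounded reversibility, with no bound on any other non-Riemannian quantity. Bishop's sharp bound on total volume is proved for all Finsler metrics; the Randers spheres of constant curvature attain it.
\end{abstract}

\maketitle

\section{Introduction}

Finsler metrics of constant flag curvature are plentiful. The Randers examples were classified in \cite{BRS04}, and Robles \cite{Ro07} showed that their geodesics are those of a Riemannian space form, carried along by a wind. The closed manifolds which support constant flag curvature are far less varied. They are hyperbolic if $K<0$, flat if $K=0$ \cite{AZ88}, and covered by a sphere if $K>0$ (see \cite{BFIMZ}).

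This paper asks what remains true when the curvature is only \emph{almost} constant, or merely bounded. In Riemannian geometry the classical answers are the sphere theorem, Gromov's theorem on almost flat manifolds \cite{Gr78} and Cheeger's finiteness theorem \cite{Ch70}. Rademacher \cite{Ra04} extended the first to Finsler metrics, with a pinching constant that depends on the reversibility. Theorems \ref{thm:flat} and \ref{thm:finite} extend the other two.

The difficulty is well known. Flag curvature controls Jacobi fields in an inner product $g_v$ that depends on the direction $v$ of the geodesic, and these inner products need not be comparable to one another. For this reason the volume comparison and finiteness theorems known to me assume more: bounds on the $S$-curvature \cite{Sh97}, on a weighted Ricci curvature \cite{Oh09}, or on the uniformity constant and $T$-curvature \cite{Zh14}. We will avoid such assumptions by letting \emph{both} ends of a geodesic vary. The uncontrolled factor then appears once at each end, and the Cauchy--Schwarz inequality removes it.

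This count is carried out in Section \ref{sec:count}. Section \ref{sec:balls} deduces two-sided estimates for the volume of balls. The finiteness theorem is proved in Section \ref{sec:finite}, and the almost flat theorem in Section \ref{sec:flat}. The last section returns to the sphere and its Randers metrics.

\subsection{Volume and reversibility}

Manifolds are connected and of dimension $n\ge2$. A Finsler metric $F$ is smooth off the zero section and positively homogeneous, and the Hessian $g_v$ of $\frac12F^2$ is positive definite at each $v\ne0$. See \cite{BCS00} for background.
\begin{itemize}
\item[$\circ$] The \emph{reversibility} of $F$ is $\sup F(-v)/F(v)$.
\item[$\circ$] The \emph{diameter} is the supremum of the $F$-distance over ordered pairs of points.
\item[$\circ$] \emph{Volume} means the Busemann measure $dV=\sigma(x)\,dx$. Here $\sigma(x)$ is chosen so that $\{F<1\}\subset T_xM$ has the volume $\omega_n$ of the Euclidean unit ball.
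\end{itemize}
Let $\M(n,\lambda)$ be the class of closed Finsler $n$-manifolds with reversibility at most $\lambda$, with $\Ric\ge-(n-1)$, and with no conjugate points on geodesics of length less than $1$. The last two conditions hold whenever $|K|\le1$.

\subsection{The results}

\begin{theorem}\label{thm:flat}
There is $\varepsilon=\varepsilon(n,\lambda)>0$ such that every member of $\M(n,\lambda)$ of diameter at most $\varepsilon$ is homeomorphic to an infranilmanifold. In particular this holds for every closed Finsler $n$-manifold of reversibility at most $\lambda$ with
\[
\max|K|\cdot\diam^2\le\varepsilon^2 .
\]
\end{theorem}

Every infranilmanifold carries Riemannian metrics with $\max|K|\cdot\diam^2$ arbitrarily small \cite{Gr78}, so the list cannot be shortened.

\begin{theorem}\label{thm:finite}
Given $D,v>0$, the members of $\M(n,\lambda)$ with diameter at most $D$ and volume at least $v$ have injectivity radius at least $r(n,\lambda,D,v)>0$. They fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\ne4$.
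\end{theorem}

The third result places no restriction on the reversibility.

\begin{theorem}\label{thm:sphere}
Let $(M,F)$ be a closed Finsler $n$-manifold.
\begin{itemize}
\item[(1)] If $\Ric\ge n-1$, then $V(M)$ is at most the volume of the round unit sphere. Equality holds if and only if $M$ is simply connected, $K\equiv1$ and the $S$-curvature vanishes.
\item[(2)] There is a constant $C_n$ such that, if $1-\varepsilon\le K\le1$ with $\varepsilon\le\frac12$, and $V(M)>C_n\varepsilon^n$, then the universal cover of $M$ is homeomorphic to $S^n$.
\end{itemize}
\end{theorem}

For Riemannian metrics, bounds on Ricci curvature and conjugate radius are handled by harmonic coordinates and smoothing \cite{AC92,PWY99}. Those tools are not used here. The price is that Theorem \ref{thm:flat} gives a homeomorphism, where Gromov's theorem gives a diffeomorphism. I do not know whether this can be improved, or whether the dependence on $\lambda$ in Theorems \ref{thm:flat} and \ref{thm:finite} is necessary.

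\subsection{Jacobi equations}\label{sec:jacobi}

Let $\pi:SM\to M$ be the unit tangent bundle and $\phi_t$ the geodesic flow. Along the geodesic $\gamma$ with initial vector $v\in SM$, choose a parallel $g_{\dot\gamma}$-orthonormal frame of the normal space. The normal Jacobi fields vanishing at $t=0$ are given by the matrix solution of
\[
Y''+\mathcal R\,Y=0,\qquad Y(0)=0,\quad Y'(0)=I .
\]
Here $\mathcal R$ is symmetric, its eigenvalues are flag curvatures, and its trace is $\Ric$. Put $J(v,t)=|\det Y(t)|$. Comparison for this equation works exactly as in Riemannian geometry. Up to the first conjugate point, $\Ric\ge-(n-1)$ gives $J\le\sinh^{n-1}t$, and $\Ric\ge n-1$ gives $J\le\sin^{n-1}t$. In the latter case equality on $(0,\pi)$ forces $\mathcal R=I$ there.

\section{Counting geodesics}\label{sec:count}

A geodesic segment is specified by its initial unit vector $v$ and its length $t$.

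\begin{proposition}\label{prop:count}
Let $(M,F)$ be a Finsler manifold, not necessarily complete, and let $E\subset M$ be a Borel set of finite volume. Let $\mathcal G$ be a Borel set of geodesic segments such that almost every ordered pair of points of $E$ is joined by a member of $\mathcal G$. If $j\ge0$ and $J(v,t)\le j(t)$ on $\mathcal G$, then
\[
V(E)\le n\omega_n\int_0^\infty j(t)\,dt .
\]
\end{proposition}

\begin{proof}
Let $\nu_x$ be the Riemannian measure induced by $g$ on the unit sphere $S_xM$. In coordinates, $d\nu_x=\sqrt{\det g_v}\;\iota_v(dv^1\wedge\dots\wedge dv^n)$. The Liouville measure
\[
d\mu=\sqrt{\det g_v}\;dx\,d\nu_x
\]
is invariant under $\phi_t$. Define a positive function on $SM$ by
\[
w(v)=\sigma(x)/\sqrt{\det g_v}\, .
\]
(The $S$-curvature is the derivative of $-\log w$ along the flow.) The integral of $\iota_v(dv^1\wedge\dots\wedge dv^n)$ over $S_xM$ is $n\omega_n/\sigma(x)$. Therefore
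\begin{equation}\label{eqn:norm}
\int_{\pi^{-1}E}w^2\,d\mu=n\omega_n\,V(E).
\end{equation}

By the Gauss lemma and the definition of $J$, the polar coordinates $(v,t)\mapsto\exp_x(tv)$ pull $dV$ back to $w(\phi_tv)J(v,t)\,d\nu_x\,dt$. Also $dV(x)\,d\nu_x=w(v)\,d\mu$. So the map sending a segment to its two endpoints pulls $dV\times dV$ back to
\[
w(v)\,w(\phi_tv)\,J(v,t)\,d\mu\,dt .
\]
Let $f$ equal $w$ on $\pi^{-1}E$ and $0$ elsewhere, and read $f(\phi_tv)$ as $0$ where the flow is undefined. The area formula, the Cauchy--Schwarz inequality and the invariance of $\mu$ give
\begin{equation}\label{eqn:cs}
V(E)^2\le\int_{\mathcal G}f(v)f(\phi_tv)J(v,t)\,d\mu\,dt
\le\int_0^\infty j(t)\,dt\int f^2\,d\mu .
\end{equation}
Now apply (\ref{eqn:norm}).
\end{proof}

Integration over the unit tangent bundle is familiar from the work of Santal\'o, Berger and Kazdan. Kim and Min \cite{KM09} used volume to prove the rigidity of reversible metrics with $K\equiv1$.

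\section{Balls in the tangent space}\label{sec:balls}

Throughout this section $(M,F)\in\M(n,\lambda)$, and $c,C$ denote positive constants depending only on $n$ and $\lambda$.

\subsection{Preliminaries}

Set $\Lambda=2\lambda\sqrt n$. By John's ellipsoid theorem and a partition of unity, there is a smooth Riemannian metric $h$ with
\[
F(v)\le|v|_h\le\Lambda F(v).
\]
Its volume form is within a factor $\Lambda^n$ of $dV$. Nothing is known about its curvature. From now until the end of Section \ref{sec:flat}, the distance $d$, balls $B(p,r)$, lengths and diameters refer to $h$ unless $F$ is mentioned. Geodesics and exponential maps are those of $F$.

Fix $x\in M$ and let $U_x=\{F<1\}\subset T_xM$. The map $e=\exp_x:U_x\to M$ is a local $C^1$ diffeomorphism. We use it to pull back the smooth structure and the metrics $F$ and $h$. By the Gauss lemma, the radial function $p\mapsto F(p)$ increases along a path in $U_x$ by at most the $F$-length of the path. Hence
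\[
F(p)\le d(0,p)\le\Lambda F(p).
\]
Moreover, paths in $M$ that start at $e(p)$ and have $F$-length less than $1-F(p)$ lift to $U_x$ starting at $p$, and so do homotopies through such paths. Put
\[
r_1=\frac1{10\Lambda},\qquad r_0=\frac{r_1}{10\,(2\Lambda)^{n+1}} .
\]

\begin{lemma}\label{lem:contract}
If $p\in B(0,r_1)\subset U_x$ and $r\le r_1$, then $B(p,r)$ is contractible inside $B(p,\Lambda r)$.
\end{lemma}

\begin{proof}
Project a path from $p$ of length less than $r$ to $M$, and lift it to $U_{e(p)}$. The lift stays in $\{F<r\}$, and $\exp_p$ maps it back to the original path. Thus
\begin{equation}\label{eqn:sandwich}
B(p,r)\subset\exp_p\{F<r\}\subset B(p,\Lambda r).
\end{equation}
It remains to show that $\exp_p$ is injective on $\{F<r_1\}$, for then the middle set is an open cell.

Let $\gamma$ be a geodesic in $U_x$ from $p$ to $q$, of $F$-length less than $r_1$. Consider the paths which follow $\gamma$ up to $\gamma(s)$, go radially to $0$, and then go radially to $q$. At the final value of $s$ this is $\gamma$ followed by a segment traversed twice, which can be retracted. So $\gamma$ is homotopic to the broken radial path $p\to0\to q$, through paths of $F$-length less than $(3+2\lambda)r_1<1$. Two such geodesics are therefore homotopic through such paths. Project this homotopy to $M$ and lift it to $U_{e(p)}$. The endpoint of the lifts is constant, so the two geodesics coincide.
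\end{proof}

\subsection{Implications of the curvature hypotheses}

The lower bound in the next lemma is of the type found by Gromov and by Greene and Petersen \cite{GP92}. We deduce it from Guth's theorem \cite{Gu17}: \emph{a closed Riemannian $n$-manifold of volume $v$ admits a continuous map to an $(n-1)$-dimensional complex whose fibres have diameter at most $C(n)v^{1/n}$.} By doubling, the same holds for compact manifolds with boundary.

\begin{lemma}\label{lem:volume}
If $p\in B(0,r_0)\subset U_x$ and $r\le r_0$, then $cr^n\le V(B(p,r))\le Cr^n$.
\end{lemma}

\begin{proof}
By (\ref{eqn:sandwich}), each ordered pair of points of $B(p,r)$ is joined by a geodesic of $U_x$ of $F$-length less than $2r$. It has no conjugate points, so $J\le\sinh^{n-1}t$ along it. Proposition \ref{prop:count}, applied to $U_x$, gives the upper bound.

For the lower bound, choose a compact connected smooth domain $\Omega$ with $B(p,r/2)\subset\Omega\subset B(p,r)$. Guth's theorem gives a map $f:\Omega\to P$, with $\dim P\le n-1$, whose fibres have diameter at most $s=CV(B(p,r))^{1/n}$. Suppose $s/r$ is smaller than a suitable constant.

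Subdivide $P$ until the preimage of each closed vertex star has diameter at most $2s$. Keep only the simplices meeting $f(\Omega)$, together with their faces. Send each vertex to a point in the preimage of its star, and extend over the skeleta using Lemma \ref{lem:contract}. This yields $g:P\to U_x$ such that $g\circ f$ moves points by at most $Cs$. Since $\dim P<n$, a small perturbation makes $g$ miss $p$.

Apply Lemma \ref{lem:contract} again, over the cells of a fine subdivision of $\Omega$ multiplied by $[0,1]$. We obtain a homotopy from the inclusion to $g\circ f$ whose tracks have diameter at most $Cs<r/2$. The tracks of $\partial\Omega$ avoid $p$. So $g\circ f$ has degree one at $p$, although it misses $p$. This contradiction shows that $s\ge cr$.
\end{proof}

\subsection{Short loops}\label{sec:loops}

We recall Gromov's pseudo-group, as in \cite{BK81}. Let $\Gamma=e^{-1}(x)$. Write $|a|=d(0,a)$ and $\Gamma_r=\{a\in\Gamma:|a|<r\}$, a finite set for $r<1$. For $a\in\Gamma_{r_1}$ identify $T_aU_x$ with $T_xM$ by $de$. Then $\theta_a=\exp_a$ maps $\{F<r_1\}$ into $U_x$ and satisfies
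\[
e\circ\theta_a=e,\qquad\theta_a(0)=a .
\]
In particular it is a local isometry. Set $ab=\theta_a(b)$. This product corresponds to concatenating short loops at $x$, and inverses correspond to reversing them. The identity element $1$ is the origin of $U_x$.

Uniqueness of lifts gives the following, as long as the lengths involved add up to less than $r_1/2$.
\begin{itemize}
\item[$\circ$] We have $\theta_{ab}=\theta_a\theta_b$, $|ab|\le|a|+|b|$, $|a^{-1}|=|a|$ and $d(a,b)=|a^{-1}b|$. So the short elements of $\Gamma$ form a cancellative local group.
\item[$\circ$] If $a\ne1$, then $\theta_a$ has no fixed point.
\item[$\circ$] If $p,q\in B(0,r)$ and $e(p)=e(q)$, then $q=\theta_a(p)$ for some $a\in\Gamma_{2r}$.
\end{itemize}
The Riemannian proof of the next lemma uses centers of mass \cite{CGT82}. A topological argument takes its place.

\begin{lemma}\label{lem:torsion}
$\Gamma_{r_0}$ contains no nontrivial finite subgroup.
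\end{lemma}

\begin{proof}
Such a group $H$ would act freely on each of the open sets
\[
W_j=\bigcup_{a\in H}B\big(a,(2\Lambda)^jr_0\big),\qquad 0\le j\le n+1 .
\]
Since $W_j\subset B(0,2(2\Lambda)^jr_0)$, Lemma \ref{lem:contract} shows that $W_j$ is contractible inside $W_{j+1}$. Let $EH$ be a contractible free $H$-complex. By induction on $j$, its $j$-skeleton maps equivariantly to $W_j$. For $j=n+1$ this is an equivariant map from an $n$-connected complex to an $n$-dimensional free $H$-space. That contradicts Dold's theorem \cite{Do83}.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

We count sheets, following Cheeger, Gromov and Taylor \cite{CGT82}. Let $r\le r_0/4$, and write $B_M$ for balls in $M$. A point of $B_M(x,2r)$ has at least $\#\Gamma_{2r}$ preimages in $B(0,4r)$. A point of $B_M(x,r)$ has at most $\#\Gamma_{2r}$ preimages in $B(0,r)$. By Lemma \ref{lem:volume},
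\begin{equation}\label{eqn:sheets}
\#\Gamma_{2r}\cdot V(B_M(x,2r))\le Cr^n,\qquad
\#\Gamma_{2r}\cdot V(B_M(x,r))\ge cr^n .
\end{equation}
Consequently
\begin{equation}\label{eqn:doubling}
V(B_M(x,2r))\le C\,V(B_M(x,r))\qquad\text{for all }x\in M,\ r\le r_0/4 .
\end{equation}

Fix $r=r_0/100$. Take a maximal $r$-separated subset of $M$, and join two of its points when their distance is less than $3r$. This graph is connected. Its degree is bounded by (\ref{eqn:doubling}), and its diameter is bounded in terms of $n,\lambda,D$. So $M$ is covered by a bounded number of $r$-balls. Applying (\ref{eqn:doubling}) along a shortest path shows that any two $r$-balls have comparable volumes. Hence every $r$-ball has volume at least $v'(n,\lambda,D,v)>0$. By (\ref{eqn:sheets}) there is an integer $m=m(n,\lambda,D,v)$ with $\#\Gamma_{2r}\le m$ at every base point.

Suppose $a\in\Gamma$ and $|a|<2r/m$. Two of $1,a,\dots,a^m$ coincide, so $a$ generates a finite subgroup of $\Gamma_{2r}$. Lemma \ref{lem:torsion} gives $a=1$. Thus $e$ is injective on $B(0,r/m)$, which contains $\{F<r/m\Lambda\}$. This bounds the injectivity radius.

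Lemmas \ref{lem:contract} and \ref{lem:volume} now hold in $M$ itself, up to a uniform radius. So the spaces $(M,h)$ have a common local contractibility function, and for $\delta\le1$ each is covered by at most $C'\delta^{-n}$ balls of radius $\delta$, with $C'=C'(n,\lambda,D,v)$. By Grove, Petersen and Wu \cite{GPW90}, a class of closed $n$-manifolds with these two properties contains finitely many homeomorphism types, and finitely many diffeomorphism types if $n\ne4$. (For $n=3$ their theorem uses the Poincar\'e conjecture, since proved by Perelman.) \hfill Q.E.D.

\section{Proof of Theorem \ref{thm:flat}}\label{sec:flat}

\subsection{Preliminaries}

Suppose that $M_i\in\M(n,\lambda)$ is a sequence of counterexamples with diameters tending to $0$. Rescale so that $\diam M_i=1$. The results of Section \ref{sec:balls} then hold with $r_0$ replaced by numbers $\rho_i\to\infty$. Choose base points $x_i$, and put
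\[
R_i=\sqrt{\rho_i},\qquad A_i=\Gamma_{R_i}\subset U_{x_i}.
\]
There are two things to prove, along a subsequence:

(i) the nontrivial elements of $\Gamma_{R_i/2}$ are nontrivial in $\pi_1(M_i)$;

(ii) the universal cover of $M_i$ is contractible, and $\pi_1(M_i)$ is virtually nilpotent.

Gromov's proof rests on commutator estimates for holonomy, which are unavailable here. We use the structure theory of approximate groups instead. It has been applied to related problems by Zamora \cite{Za24} and by Zamora and Zhu \cite{ZZ}.

Every point of $B(0,\rho_i)$ is within distance $1$ of $\Gamma$. So $A_i^2\subset\Gamma_{2R_i}\subset A_i^3$ for large $i$. By Lemma \ref{lem:volume}, a maximal $R_i$-separated subset of $\Gamma_{2R_i}$ has bounded cardinality, and the corresponding left translates of $A_i$ cover $A_i^2$. Products of any fixed number of elements of $A_i$ are defined for large $i$. Thus the $A_i$ are \emph{local approximate groups} in the sense of \cite{BGT12}, with a uniform constant. By Lemma \ref{lem:torsion}, $A_i^4$ contains no nontrivial finite subgroup.

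Fix a nonprincipal ultrafilter. In this subsection and the next, limits and ``almost all'' refer to it. A set or map is \emph{internal} if it is an ultraproduct of sets or maps.

The following is the theorem of Breuillard, Green and Tao \cite[Theorem 4.2]{BGT12}, combined with their description of nilprogressions in normal form \cite[Appendix C]{BGT12}. The finite subgroup in their statement is trivial in our case.

\begin{theorem}[\cite{BGT12}]\label{thm:bgt}
There is an integer $d$ and, for almost all $i$, there are elements $u_1,\dots,u_d$ and numbers $N_1,\dots,N_d$, with each $N_j\to\infty$, such that the following hold.
\begin{itemize}
\item[(1)] The products $u_1^{m_1}\cdots u_d^{m_d}$ with $|m_j|\le N_j$ are distinct and lie in $A_i^4$. Their number is at least a fixed positive multiple of $\#A_i$.
\item[(2)] The exponents multiply according to a polynomial group law on $\Z^d$ of bounded degree. Its $j$-th component is $m_j+m_j'$ plus a polynomial in the coordinates of lower index, and is $O(N_j)$ in the above range.
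\end{itemize}
\end{theorem}

\subsection{Short loops are essential}

\begin{lemma}\label{lem:global}
For almost all $i$ there is an injective map $\Phi_i$ from $A_i$ to a group, with $\Phi_i(ab)=\Phi_i(a)\Phi_i(b)$ whenever $a,b,ab\in A_i$.
\end{lemma}

\begin{proof}
Let $A$ be the ultraproduct of the $A_i$. Since $R_i/\rho_i\to0$, the union $G=\bigcup_mA^m$ is a group. We will embed $G$ in an ultraproduct of groups by a homomorphism which is internal on $A$. The lemma then follows from \L o\'s's theorem.

\emph{A Lie group.} Use the coordinates $m_j/N_j$. The law in Theorem \ref{thm:bgt} makes $\R^d$ a nilpotent Lie group $L_i$, with a subgroup $\Delta_i=\prod_jN_j^{-1}\Z$ generated by $u_1,\dots,u_d$. The law has bounded degree and is bounded on a fine grid in the unit cube, so its coefficients are bounded. Hence the $L_i$ converge to a nilpotent Lie group $L$ with underlying manifold $\R^d$. Because the laws are triangular, the logarithms of the $L_i$ are polynomial maps converging to that of $L$.

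Let $\Delta$ be the group of bounded elements in the ultraproduct of the $\Delta_i$, and let $\Delta(t)$ be the part lying in $[-t,t]^d$. Taking limits gives a homomorphism $\st:\Delta\to L$, which is onto because $N_j\to\infty$. Theorem \ref{thm:bgt} gives an injective multiplicative map $\psi_0:\Delta(1)\to A^4$.

For $g\in\Delta$, join $0$ to $\st(g)$ by a path in $L$. Subdivide it finely, lift the division points to $1=g_0,g_1,\dots,g_l=g$, and put
\[
\psi(g)=\psi_0(g_0^{-1}g_1)\cdots\psi_0(g_{l-1}^{-1}g_l).
\]
Since $L$ is simply connected, the usual monodromy argument shows that this is independent of the choices and defines a homomorphism $\psi:\Delta\to G$. As cubes are connected, $\psi=\psi_0$ on $\Delta(\frac12)$. Each element of $\Delta(t)$ is a product of a bounded number of elements of $\Delta(\frac12)$. So $\psi$ is internal on each $\Delta(t)$.

\emph{The kernel.} Let $Z=\ker\psi$. It meets $\Delta(\frac12)$ trivially, so $\st$ embeds it as a discrete subgroup of $L$. If $z\in Z$, then $[z,u_j]$ lies in $Z$ and has limit $0$, so it is trivial. Hence $z$ is represented by central elements of the $\Delta_i$. A discrete abelian subgroup of $L$ is a lattice in a vector subgroup. So $Z$ has a basis $z_1,\dots,z_s$ for which the vectors $\log\st(z_j)$ are linearly independent.

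Let $Z_i\subset\Delta_i$ be the central subgroup generated by representatives of this basis. In $L_i$ we have $\log\prod z_j^{m_j}=\sum m_j\log z_j$. By linear independence in the limit, a bounded element of the ultraproduct of the $Z_i$ has bounded exponents $m_j$, and so belongs to $Z$. It follows that
\[
G':=\psi(\Delta)\cong\Delta/Z
\]
embeds in the ultraproduct $Q$ of the groups $\Delta_i/Z_i$. This embedding is internal on each $\psi(\Delta(t))$.

\emph{The index.} Let $T=\psi(\Delta(\frac12))\subset A^4$. Its cardinality is comparable to that of $A$, and therefore to that of each $A^m$. A maximal disjoint family of translates $aT$, $a\in A^3$, is thus finite, and the corresponding sets $aTT^{-1}$ cover $A^3$. This has two consequences. First, $A^3\cap G'\subset\psi(\Delta(t))$ for some $t$, so this intersection is internal. Second, $A$ meets only a finite number $k_0$ of left cosets of $G'$.

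Let $B$ be the ultraproduct of the sets $\Gamma_{R_i/k_0}$. It is symmetric, and it generates $G$ because $\Gamma$ is $1$-dense. The sets $B^jG'$ grow strictly until they fill $G$. Since $B^{k_0}\subset A$, we conclude that $G=AG'$.

Choose coset representatives $a_1,\dots,a_k\in A$, and write
\[
ga_l=a_{\tau_g(l)}\,c(g,l),\qquad c(g,l)\in G'.
\]
Then $g\mapsto(\tau_g,c(g,\cdot))$ is an injective homomorphism from $G$ to the wreath product of $Q$ with the symmetric group on $k$ letters. For $g\in A$ the elements $c(g,l)$ lie in $A^3\cap G'$. So this homomorphism is internal on $A$.
\end{proof}

To deduce (i), triangulate $M_i$ finely with $x_i$ as a vertex. For each vertex $y$ choose $\tilde y\in e^{-1}(y)$ with $d(0,\tilde y)\le1$, taking $\tilde x_i=0$. The lift of an edge $yz$ that starts at $\tilde y$ ends at $\theta_{a(y,z)}(\tilde z)$ for a unique $a(y,z)\in\Gamma_3$. For each triangle $yzw$ we have $a(y,z)a(z,w)=a(y,w)$. So $\Phi_i\circ a$ is a cocycle, and it defines a homomorphism on $\pi_1(M_i)$.

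Given $b\in\Gamma_{R_i/2}$, project a path from $0$ to $b$ of length less than $R_i/2$, and approximate the resulting loop by an edge loop. The partial products of the $a(y,z)$ along it lie in $A_i$, and the full product is $b$. The homomorphism therefore sends the class of this loop to $\Phi_i(b)$. Since $\Phi_i$ is injective, (i) follows.

\subsection{The universal cover}

Pass to a subsequence on which (i) holds. Let $X_i$ be the universal cover of $M_i$, with a base point $o_i$ over $x_i$. By (i) and Subsection \ref{sec:loops}, the lift of $e$ maps $B(0,R_i/4)$ bijectively onto $B(o_i,R_i/4)$. Every point of $X_i$ can be moved to within distance $1$ of $o_i$ by a deck transformation. So the conclusions of Lemmas \ref{lem:contract} and \ref{lem:volume} hold for all balls in $X_i$ of radius at most $R_i'=R_i/10\Lambda$.

Let $\Sigma$ be the set of deck transformations moving $o_i$ by at most $3$. Then $\Sigma^m$ contains all those moving $o_i$ by at most $m$, and its elements move $o_i$ by at most $3m$. The volume estimate gives $\#\Sigma^{2m+1}\le C\,\#\Sigma^m$ for $2\le m\le R_i'/10$. Breuillard and Tointon \cite[Theorem 1.1]{BT16} proved that such an inequality, for a single $m\ge m_0(C)$, implies $\#\Sigma^{2l}\le C'\,\#\Sigma^l$ for all $l\ge m$, where $C'$ depends only on $C$.

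So for large $i$ the group $\pi_1(M_i)$ has polynomial growth, and it is virtually nilpotent by \cite{Gr81}. Moreover the volume on $X_i$ is doubling at all scales, uniformly in $i$.

\begin{lemma}\label{lem:limit}
If $t_i\to\infty$, then a subsequence of the rescaled spaces $t_i^{-1}X_i$, with any base points, converges in the pointed Gromov--Hausdorff sense to a space homeomorphic to a Euclidean space.
\end{lemma}

\begin{proof}
Doubling gives a limit $X$ of finite dimension. The deck groups are discrete, and their quotients have diameter $t_i^{-1}\to0$. In this situation Zamora \cite{Za24} proves that $X$ is a nilpotent locally compact group. He also proves that if $X$ is semi-locally simply connected, then $\pi_1(X)$ is a subgroup of a quotient of $\pi_1(X_i)$ for large $i$.

Our $X$ is connected, locally connected and finite dimensional, so it is a Lie group \cite{MZ55}. The $X_i$ are simply connected, so $X$ is a simply connected nilpotent Lie group.
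\end{proof}

\begin{lemma}\label{lem:fill}
For each $k\ge0$ there is $C_k$ such that, for large $i$ and all $r>0$, every map $S^k\to X_i$ whose image has diameter at most $r$ extends to a map of the disc $D^{k+1}$ whose image has diameter at most $C_kr$.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Assume it in dimensions less than $k$. We first show that there is a constant $C$ with the following property for large $i$.
\begin{itemize}
\item[$(*)$] Every $f:S^k\to X_i$ of diameter at most $r$ extends over the $k$-skeleton of some triangulation of $D^{k+1}$, in such a way that the whole image has diameter at most $Cr$, and the boundary of each $(k+1)$-simplex has image of diameter at most $r/2$.
\end{itemize}
Otherwise there are maps $f_i$ and radii $t_i$, along a subsequence, for which $(*)$ fails with constants tending to infinity. Balls of radius at most $R_i'$ contract in balls $\Lambda$ times larger, so $t_i\to\infty$. Rescale by $t_i^{-1}$, choose base points in the images of the $f_i$, and pass to the limit $X$ of Lemma \ref{lem:limit}.

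Triangulate $S^k$ so finely that $f_i$ maps simplices to sets of diameter $o(1)$. Transfer the images of the vertices to $X$. Since $X$ is a manifold, we may extend to $f_i':S^k\to X$, with simplices of diameter $o(1)$. These maps take values in a fixed compact set. So they extend over $D^{k+1}$ with values in a larger fixed compact set.

Now triangulate $D^{k+1}$ so that the images of its simplices have diameter $o(1)$. Transfer the interior vertices back to $X_i$, and use $f_i$ on the boundary. The inductive hypothesis extends this map over the $k$-skeleton, again with simplices of diameter $o(1)$. Thus $f_i$ satisfies $(*)$ with a bounded constant, a contradiction.

Given $f$, apply $(*)$. Apply it again to the boundary of each $(k+1)$-simplex, with $r/2$ in place of $r$, and continue. After finitely many steps the remaining spheres have diameter at most $1$, and Lemma \ref{lem:contract} fills them. The resulting disc lies within distance $C(r+r/2+\cdots)+2\Lambda r$ of the image of $f$.
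\end{proof}

\subsection{Conclusion}

For large $i$, Lemma \ref{lem:fill} gives $\pi_k(X_i)=0$ for all $k\le n$. An $n$-connected $n$-manifold is contractible, so (ii) holds.

A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold. This is due to Farrell and Hsiang \cite{FH83} for $n\ge5$, and to Freedman and Quinn \cite[\S11.5]{FQ90} for $n=4$. It follows from geometrization for $n=3$, and is classical for $n=2$. So $M_i$ is not a counterexample. \hfill Q.E.D.

\section{$S^n$ and its Randers metrics}

\subsection{The volume bound}

Suppose $\Ric\ge n-1$. Minimizing geodesics have length at most $\pi$, and $J\le\sin^{n-1}t$ along them. Apply Proposition \ref{prop:count} with $E=M$ and with $\mathcal G$ the set of minimizing segments. It gives
\[
V(M)\le n\omega_n\int_0^\pi\sin^{n-1}t\,dt,
\]
and the right side is the volume of the round sphere.

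Suppose equality holds. The universal cover is closed and obeys the same bound, so $M$ is simply connected. Equality in (\ref{eqn:cs}) forces $J=\sin^{n-1}t$ and $w\circ\phi_t=w$ for $0<t<\pi$. These say that $K\equiv1$ and that the $S$-curvature vanishes.

Conversely, suppose $M$ is simply connected and $K\equiv1$. Then all geodesics minimize up to length $\pi$ \cite[\S2]{BFIMZ}, so almost every pair of points is joined by exactly one geodesic of length less than $\pi$. If $w$ is also invariant, both inequalities in (\ref{eqn:cs}) are equalities. This proves part (1) of Theorem \ref{thm:sphere}.

\subsection{Pinching}

Suppose $1-\varepsilon\le K\le1$, and let $\mathcal I=[\pi,\pi/\sqrt{1-\varepsilon}\,]$. A geodesic shorter than $\pi$ has index $0$. A geodesic longer than $\pi/\sqrt{1-\varepsilon}$ has index at least $n-1$. The Jacobi equation gives
\[
Y(t)=(\sin t)I+\int_0^t\sin(t-s)\,(I-\mathcal R(s))\,Y(s)\,ds .
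\]
Since $\|I-\mathcal R\|\le\varepsilon$, Gronwall's inequality yields $\|Y(t)\|\le C\varepsilon$ for $t\in\mathcal I$, with $C$ absolute. So $J\le(C\varepsilon)^{n-1}$ on an interval of length at most $C\varepsilon$.

By Proposition \ref{prop:count}, if almost every pair of points were joined by a geodesic with length in $\mathcal I$, then $V(M)\le C_n\varepsilon^n$. Under the hypothesis of part (2), therefore, a set of pairs of positive measure admits no such geodesic. By Sard's theorem one of these pairs is not conjugate along any geodesic.

Morse theory shows that the space of paths between these two points has the homotopy type of a complex with no cells in dimensions $1,\dots,n-2$. Hence $\pi_k(M)=0$ for $2\le k\le n-1$. The universal cover is closed, so it is a homotopy sphere, and is homeomorphic to $S^n$. \hfill Q.E.D.

\subsection{The Katok examples}

A Randers metric of curvature $1$ on $S^n$ is obtained from the round metric by translating each unit ball along a Killing field $W$ with $a=\max|W|<1$ \cite{BRS04,Ro07}. Translation does not change the Busemann measure. So every one of these metrics attains the bound in Theorem \ref{thm:sphere}(1). In contrast with the Riemannian case, the maximum is attained by infinitely many non-isometric metrics.

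Their reversibility is $(1+a)/(1-a)$, which is unbounded. Rademacher's condition $(\lambda/(1+\lambda))^2<K\le1$ thus allows less and less pinching as $a\to1$. Their volume is constant, so Theorem \ref{thm:sphere}(2) allows the same pinching around all of them.

\end{document}
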